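# Hyperbolic Strange Attractors in the Mackey–Glass Equation: Existence of Physical Measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Mackey–Glass equation has a uniformly hyperbolic strange attractor for an open set of parameters. This holds for every exponent $n\ge 8$ and every sufficiently large ratio of production to decay, with a suitable delay. The attractor is of Smale–Williams type and can be given any number of positive Lyapunov exponents. It supports a physical measure, to which the time averages of almost all histories in an open set converge. The proof shows that every finite-dimensional $C^1$ map is approximated by a return map of the equation that contracts all remaining directions. No computer assistance is used.

## 1 Introduction

This paper concerns the long-time behaviour of positive solutions to the Mackey–Glass equation
$$x'(t)=-\gamma x(t)+rf(x(t-\tau)),\qquad f(x)=\frac{x}{1+x^n},\tag{1.1}$$
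where $\gamma,r,\tau>0$. We write $S_t$ for its semiflow on the set $C_+$ of positive functions in $C[-\tau,0]$. The equation was introduced as a model of blood cell production [13]. Simulations, usually with $n=9.65$ or $n=10$, show chaotic attractors, which have several positive Lyapunov exponents at longer delays [7].

**Key objectives.** Chaos was proved early on for specially constructed nonlinearities; see [1, 12] and the survey [18]. For (1.1) itself, Hénot, Lessard and Mireles James [9] recently gave a computer-assisted proof of a transverse homoclinic orbit. This yields a chaotic invariant set, but such a set need not attract typical solutions.

Van den Bosch, van Gaans and Verduyn Lunel [3] construct invariant measures for (1.1), with and without noise, as limits of Krylov–Bogoliubov averages; see also [4]. Without noise, these measures could sit on an equilibrium or a periodic orbit. As [3] points out, what is missing is a strange attractor and its physical measure in the sense of [6]. Our objective is to produce both, in a form that survives changes of the parameters.

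**Main results.** The *solenoid map* is the shift on the space of two-sided orbits of the doubling map of the circle [16]. Below, "almost every $\varphi$" means that $\log\varphi$ is distributed according to an arbitrary Gaussian measure of full support on $C[-\tau,0]$.

**Theorem 1.1** (see §5). *Fix $n\ge8$ and an integer $k\ge1$. Whenever $r/\gamma$ is sufficiently large, there is a delay $\tau$ such that, for all parameters in a neighbourhood of $(\gamma,r,n,\tau)$ in $\mathbb R^4$, equation (1.1) has a compact invariant set $\Lambda\subset C_+$ with the following properties.*

1. *$\Lambda$ is asymptotically stable. It consists of the orbits through a compact set $\Lambda_0$ on which a return map is conjugate to the product of $k$ solenoid maps.*
2. *This return map is uniformly hyperbolic on $\Lambda_0$, with $k$ unstable directions.*
3. *$\Lambda$ is the support of an ergodic invariant probability measure $\nu$ with exactly $k$ positive Lyapunov exponents. For almost every $\varphi$ in an open subset of $C_+$ containing $\Lambda_0$,*
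$$\frac1t\int_0^t\delta_{S_s\varphi}\,ds\to\nu\quad\text{weakly as }t\to\infty.$$

The theorem follows from the next result. Its essential feature is that the transverse variable $v$ is contracted, so that hyperbolic attractors of $G$ become attractors in the full phase space.

**Theorem 1.2** (see §5). *Fix $n\ge 8$, a $C^1$ map $G:\mathbb R^k\to\mathbb R^k$, a closed ball $D\subset\mathbb R^k$ and $\epsilon_0>0$. Whenever $r/\gamma$ is sufficiently large, there are a delay $\tau$, a Banach space $E$ and a hypersurface $\Sigma\subset C_+$ with coordinates $(w,v)\in\mathbb R^k\times E$, affine in $\log\varphi$, such that the following holds. On $D\times\{\|v\|\le1\}$ there is a $C^2$ return map $\Pi(\varphi)=S_{t(\varphi)}\varphi\in\Sigma$ that is $\epsilon_0$-close in $C^1$ to $(w,v)\mapsto(G(w),0)$.*

Return maps are not required to be first returns.

Smale–Williams attractors have been observed numerically in purpose-built delay systems [11]. Realisation theorems for delay equations [8] and results on universal dynamics [14, 17] vary the system in an infinite-dimensional space, whereas here only $r/\gamma$ and $\tau$ are chosen. The idea of building general maps from shears is taken from Turaev's work [17]. Reducing a delay equation with a large parameter to a recurrence is a classical method for relaxation oscillations [10].

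**Scope and outlook.** The classical exponents are covered, but the classical ratio $r/\gamma=2$ is not. Our ratio is very large, and $\gamma\tau$ is of order $\log(r/\gamma)$. The attractor is local, and we make no claim about histories outside its basin. We also leave open how much weight the stationary measures of the noisy equation in [3] give to it.

**Organisation.** In §2 we outline the method and show that a ring of polynomial maps can imitate any map. In §3 we reduce (1.1) to a recurrence. In §4 we show how this recurrence generates a prescribed polynomial. The main theorems are proved in §5.

## 2 Towards the existence of attractors

For large $r/\gamma$, the solutions we study consist of high plateaus separated by *gaps*, where $x$ drops below $1$. Each gap reappears about two delays later, so a solution is described by a ring of $M$ recurring gaps.

Inside each gap lives a bump. Its size evolves by an expanding map until the bump is erased and the process restarts. From time to time the bump displaces the right edge of its gap slightly, and this edge determines the left edge of the next gap in the ring. The itinerary of the bump is encoded in the fine digits of the gap's length. By choosing the itinerary, we make the total displacement per cycle an arbitrary polynomial of the rescaled length.

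### 2.1 Notation and conventions

Rescale time so that $\gamma=1$, and write $R$ for the production rate. Put
$$m=n-1\ge7,\qquad R=ne^{mh},\qquad \varepsilon=e^{-(1-\frac1{3m})h},\qquad \eta=e^{-(1-\frac2{3m})h},\qquad\kappa=\frac{\log h}{h}.$$
All asymptotics refer to $h\to\infty$, and constants $c,C$ do not depend on $h$. We write $A\asymp B$ if $c\le|A/B|\le C$. The symbol $O(h^{-\infty})$ means $O(h^{-j})$ for every $j$. Set
$$F(t,X)=e^tf(e^{-t}X),\qquad c_1=\int_{\mathbb R}F(t,e^{nt})\,dt,\qquad\omega=(m-1)h+\log(nc_1).$$

We allow complex solutions with values in a narrow sector around the positive axis, so that derivative bounds follow from Cauchy's estimates. In such a sector $F$ is holomorphic in $X$, $\log F$ is Lipschitz in $\log X$, and
$$|F(t,X)|\asymp\min\{|X|,\,e^{nt}|X|^{-m}\}\le e^t.\tag{2.1}$$
Sums and integrals of terms in a narrow sector involve no cancellation, so they preserve relative errors up to a constant. When a complex parameter appears in an inequality or as the endpoint of an interval, its real part is meant.

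### 2.2 A ring of polynomial maps

Let $M=2k+1$. Given real polynomials $P_l$, $l\in\mathbb Z/M$, define $\mathcal T:\mathbb R^M\to\mathbb R^M$ by
$$\mathcal T(\xi)_l=\xi_l+P_l(\Delta_l\xi),\qquad \Delta_l\xi=\xi_l-\xi_{l-1}.\tag{2.2}$$
This map commutes with translation along $\mathbf 1=(1,\dots,1)$. It therefore acts on $W=\mathbb R^M/\mathbb R\mathbf 1\cong\mathbb R^k\times\mathbb R^k$.

**Lemma 2.1.** *Let $G:\mathbb R^k\to\mathbb R^k$ be $C^1$. On any compact subset of $W$, the map $(w,w')\mapsto(G(w),0)$ is a $C^1$ limit of iterates $\mathcal T^K$ of maps (2.2).*

*Proof.* Call $\xi\mapsto\xi+g(\Delta_l\xi)e_l$, with $g$ smooth, *elementary*. Let $\mathcal G$ be the $C^1_{\rm loc}$ closure of the semigroup that these maps generate on $W$.

The semigroup contains the one-parameter groups generated by $e_l\otimes\Delta_l$. For $j=l,\dots,l+M-3$ we have
$$[e_{j+1}\otimes\Delta_{j+1},\,e_j\otimes\Delta_l]=-e_{j+1}\otimes\Delta_l.$$
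These operators thus generate $\mathfrak{gl}(W)$. Hence $\mathcal G$ contains $GL^+(W)$ and, by closure, all singular linear maps.

Let $e\in W$, and let $\beta,\mu$ be linear forms with $\beta(e)=0$ and $\mu(e)=1$. The pair $(e/s,\beta+s\mu)$ is conjugate under $GL^+(W)$ to $(e_0,\Delta_0)$. So $\mathrm{id}+g(\beta+s\mu)e\in\mathcal G$, and letting $s\to0$ gives the shear $\mathrm{id}+g(\beta)e$. Polynomials are linear combinations of powers of linear forms, so $\mathcal G$ contains $(w,w')\mapsto(w,w'+G(w))$. Composing with singular linear maps gives $(G(w),0)$.

It remains to imitate a composition of $K$ elementary maps. Write the $t$-th as $\xi_l\mapsto\xi_l+g_{t,l}(\Delta_l\xi)$, for $0\le t<K$. Take $C$ large, and put $b^t=tC(0,1,\dots,M-1)$ for $t<K$ and $b^K=0$. Prescribe
$$P_l(\Delta_lb^t+x)=b_l^{t+1}-b^t_l+g_{t,l}(x),\qquad |x|\le C/3.$$
For each $l$ these intervals are disjoint, and $\mathcal T^K$ equals the given composition on the compact set. Finally, approximate each $P_l$ in $C^1$ by a polynomial. ∎

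## 3 Reduction to a recurrence

### 3.1 Windows, plateaus and states

Fix $N\ge2$ and put $M=2N-1$. For real $d$ with $|d-(n-1/m)h|\le\log^2h$, define
$$T=2d+2h+\omega,\qquad\tau=(N-1)T+d+h,\qquad t_-=-\omega-\tfrac h2,\qquad t_+=d+\tfrac h2.$$
Then $MT=2\tau+\omega$. For a solution $x$, put
$$X_i(t)=e^tx(iT+t),\qquad Z_i(t)=R^{-1}e^tx(iT+\tau+t).$$
Direct substitution gives
$$Z_i(t)=R^{-1}e^{-d-h}X_{i+N-1}(t+d+h)=c_1e^dX_{i+N}(t-d-h-\omega),\tag{3.1}$$
$$Z_i'(t)=F(t,X_i(t)),\qquad X_{i+M}'(t)=\frac{nc_1^me^{nt}Z_i(t+\omega)^{-m}}{1+\varrho_i(t+\omega)^{-n}},\tag{3.2}$$
where $\varrho_i(s)=Re^{-s}Z_i(s)$.

We call $X_i|_{[t_-,t_+]}$ *window* $i$ and $Z_i|_{[-h/2,t_+]}$ *plateau* $i$. By (3.1) these pieces tile the time axis, with plateau $i$ between windows $i+N-1$ and $i+N$. We place the initial history on $[t_+,t_++\tau]$. It consists of plateaus $1-N,\dots,0$ and windows $1,\dots,N-1$. The indices $j+sM$ with $|j|<N$ form *step* $s$.

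In a window we shall have $X\approx e^p+H(t)+e^{nt-mq}$, where $p,q$ are the *edges* of the gap and $H$ is the *bump*. A *state* is a quadruple $(p,q,y,z)$, in which $e^y$ and $e^z$ stand for $X(2h)$ and $Z(2h)$. It is *admissible* if $|p|\le1$, $|q-(n-1/m)h|\le\log^2h$, and it has one of two types.

* **Type A:** $-1\le y\le 3h/2$ and $e^z=e^yh(2-\theta)$ with $-1/2\le\theta\le3/2$. We use $\theta$ in place of $z$ and put $V(s)=e^y(s-h\theta)+e^{ns-mq}/n$.
* **Type B:** $|y-mh|\le h^{2/3}$ and $0\le z\le h^{2/3}$. We put $V(s)=e^z+e^{ns-my}/n$.

The imaginary parts of the coordinates must be below a small constant. All our estimates remain valid on a fixed small complex neighbourhood of the admissible set.

A state emits a bump $H$ of *size* $Y$, and a *kick* $u$:
$$H(t)=nc_1^m\int_{2h-\omega}^te^{n\sigma}V(\sigma+\omega)^{-m}d\sigma,\qquad e^Y=H(\infty),\qquad c_1e^{q+u}=\int_{\mathbb R}F(t,e^y+e^{nt-mq})\,dt.$$
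Here $H=0$ for $t\le2h-\omega$. Since $|V|\ge c$, we have $|H(t)|\le Ce^{nt}$. The recurrence is
$$\begin{aligned}p_{i+M}&=p_i+u_{i+N-1},& y_{i+M}&=\log(e^{p_{i+M}}+e^{Y_i}),\\ q_{i+M}&=q_i+u_i,& z_{i+M}&=\log\int_{-\infty}^{2h}F(t,e^{p_{i+M}}+H_i(t))\,dt.\end{aligned}\tag{3.3}$$

The kick satisfies
$$u=c_1^{-1}e^{y-q}(q-y+O(1)).\tag{3.4}$$
Indeed, without the term $e^y$ the defining integral equals $c_1e^q$. Adding $e^y$ changes the integrand by $O(e^t)$ for $t\le y$, by $e^y(1+O(e^{y-t}+e^{t-q}))$ on $[y,q]$, and by $O(e^{y+q-t})$ for $t\ge q$. In particular, $u=O(\varepsilon)$ for type A.

A state is *pure* if $y,z$ are given by (3.3) with zero bump. Given $\mathbf p=(p_j)_{|j|<N}$, put $q_j=d+p_{j+N}$, with indices modulo $M$. The *pure history* with edges $\mathbf p$ has windows and plateaus
$$X_j(t)=e^{p_j}+e^{nt-mq_j},\qquad Z_j(t)=\int_{-\infty}^tF(s,e^{p_j}+e^{ns-mq_j})\,ds.$$
Within bounded distance of the ends of a plateau, $Z_j$ equals $e^{nt-mp_j}/n$ on the left and $c_1e^{q_j}$ on the right, up to a factor $1+O(\varepsilon)$. By (3.1), adjacent formulas agree there to the same accuracy.

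### 3.2 Solution estimates

**Proposition 3.1.** *Let the initial history be within a factor $1+O(\eta)$ of a pure history with $|\mathbf p|=o(1)$. Assign the pure states to step $0$, and for $i\ge N$ put*
$$e^{p_i}=X_i(t_-),\qquad q_i=d+p_{i+1-N},\qquad e^{y_i}=X_i(2h),\qquad e^{z_i}=Z_i(2h).$$

1. *As long as the states are admissible, (3.3) holds with errors $O(\eta)$, uniformly in $i$.*
2. *Suppose moreover that $L\ge5$ and that all bumps emitted in step $L-1$ are $O(\varepsilon)$. For real $|s|\le1$, the history after time $LMT+s$ is within a factor $1+O(\varepsilon)$ of the pure history with edges $p_{j+LM}-s$.*

*Proof.* Let $s_i=\operatorname{Re}(y_i+mq_i)/n+h/4$ for type A, and $s_i=\operatorname{Re}(z_i+my_i)/n+h/4$ for type B. Denote by $\alpha_i^1,\dots,\alpha_i^4$ the largest relative errors in
$$\begin{aligned}X_i&\approx e^{p_i}&&\text{on }[t_-,-h/2],\\ X_i&\approx e^{y_i}+e^{nt-mq_i}&&\text{on }[2h,t_+],\\ X_i&\approx e^{p_i}+H_{i-M}+e^{nt-mq_i}&&\text{on }[t_-,t_+],\\ Z_i&\approx V_i&&\text{on }[2h,s_i],\end{aligned}$$
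with zero bump in step $0$. We treat the pieces in temporal order, assuming only that earlier errors are small.

*From window to plateau.* By (3.1),
$$Z_i(-h/2)=n^{-1}e^{-nh/2-mp_i}\big(1+O(\varepsilon+\alpha^2_{i+N-1})\big).\tag{3.5}$$
For type A we have $|X_i|e^{-t}\le Ce^{-h/2}$ on $[2h,s_i]$, so $F=X_i(1+O(\varepsilon))$ there. For type B we have $|X_i|e^{-t}\ge e^{h/2}$ and $e^{nt-mq_i}=O(\varepsilon e^{y_i})$ on this interval, so $F=e^{nt-my_i}(1+O(\varepsilon+\alpha_i^2))$. Integration from $2h$ gives
$$\alpha_i^4=O(\varepsilon+\alpha_i^2).\tag{3.6}$$

Integration up to $2h$ gives the formula for $z_i$ in (3.3), with error $O(\varepsilon+\alpha^3_i)$. By (2.1), times $t\le2h$ contribute only $O(e^{2h})$ to $Z_i(t_+)$ and to the integral defining $u_i$. Times $t\ge t_+$ contribute $O(\varepsilon e^{q_i})$ to the latter. Hence (3.1) gives
$$p_{i+N}=q_i-d+u_i+O(\varepsilon+\alpha_i^2).\tag{3.7}$$
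Together with $q_i=d+p_{i+1-N}$, this yields the formulas for $p$ and $q$ in (3.3).

We also have, on the whole plateau,
$$|Z_i(s)|\ge c\min\{e^{ns-m\zeta},e^{\zeta}\}\tag{3.8}$$
for $\zeta=0$, for $\zeta=q_i$, and in type B for $\zeta=y_i$. For $\zeta=0$, use (3.5) and $X_i\asymp1$ for $t\le0$. This case implies the others when $s\le2h+1$. For larger $s$, integrate the following consequences of (2.1): $F\asymp e^{nt-my_i}$ on $[2h,y_i]$ in type B, and $F\asymp X_i$ on $[\max(2h,y_i),q_i]$.

*From plateau to window.* On $[t_+,t_++\omega]$, identity (3.1) gives $Z_i=c_1e^{q_{i+M}}(1+O(\alpha^1_{i+N}))$. On $[0,q_i]$, (3.8) gives $|Z_i(s)|\ge ce^{s-mq_i/n}$, whence
$$|\varrho_i|^{-n}\le Ce^{mq_i-mnh}=O(\varepsilon).$$
On the rest of $[-h/2,t_++\omega]$ we have $|\varrho_i|\ge e^{h/3}$. So the denominator in (3.2) is $1+O(\varepsilon)$. We integrate (3.2) over four ranges of $s=t+\omega$.

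(a) By (3.8), the range $[-h/2,2h]$ contributes at most $Ce^{-n\omega}(e^{(m^2-1)h/2}+e^{2nh})=O(\varepsilon)$.

(b) On $[2h,s_i]$ the contribution is $H_i(t)(1+O(\varepsilon+\alpha_i^4))$.

(c) On $[s_i,t_+]$, the contribution and the increment of $H_i$ are both $O(\varepsilon(1+|e^{Y_i}|))$. To see this, bound $|Z_i|^{-m}$ by (3.8). The exponentially growing term of $V_i$ gives a tail of size at most $h^Ce^{-n(m-1)h/4}|e^{Y_i}|$. The range $s\ge q_i$ gives $O(e^{n(t_+-\omega)-mq_i})=O(\varepsilon)$. In type B, the remaining range $[y_i,q_i]$ gives at most
$$Ce^{-n\omega}\int_{\mathbb R} e^{ns}(e^{y_i}+e^{ns-mq_i})^{-m}ds=e^{-m(m-2)h+o(h)}.$$

(d) On $[t_+,t_++\omega]$ we have $X'_{i+M}=ne^{nt-mq_{i+M}}(1+O(\varepsilon+\alpha^1_{i+N}))$.

Since $\omega-h/2<s_i<\omega+2h<t_+$ and $|H_i(t)|\le Ce^{nt}$, it follows that
$$\alpha^1_{i+M}=O(\varepsilon),\qquad\alpha^2_{i+M}=O(\varepsilon+\alpha^1_{i+N}),\qquad\alpha^3_{i+M}=O(\varepsilon+\alpha^1_{i+N}+\alpha_i^4).\tag{3.9}$$
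The formula for $y_{i+M}$ follows too, with error $O(\varepsilon+\alpha^4_i)$.

*Conclusion.* The first part of the proof applies to the pure profiles, so the induction starts with errors $O(\eta)$. The bounds (3.6) and (3.9) are triangular, in the order $\alpha^1,\alpha^2,\alpha^4,\alpha^3$. All errors therefore stay $O(\eta)$, and they are $O(\varepsilon)$ from step $4$ on. This proves assertion 1.

Assertion 2 for $s=0$ follows from $\alpha^3=O(\varepsilon)$, (3.5) and (3.7). A time shift by $s$ subtracts $s$ from all edges in the pure formulas. These formulas agree near the junctions, and $\alpha^1$ controls the solution just beyond the last one. ∎

## 4 The dynamics of a single gap

In this section we study the map $(y,z)\mapsto(y',z')$ in (3.3), with the edges as parameters.

### 4.1 One-step estimates

For type A put $\ell=(y+mq)/n-h\theta$ and $t_0=\operatorname{Re}(y+mq)/n-\omega$. For type B put $t_0=\operatorname{Re}(z+my)/n-\omega$. Then $\ell\asymp h$ and $ch\le t_0\le1.1h$. A state of type A is *low* if $y\le h^{3/5}$.

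**Lemma 4.1.** *The following estimates hold for admissible states.*

1. *For type A, $Y=c+mq-n\omega-(m-1)(y+\log\ell)+O(\kappa)$. For type B, $Y=c+my-n\omega-(m-1)z+O(\kappa)$.*
2. *If $h^{1/3}\le Y\le1.45h$, then $h\theta'=\max(t_0,\operatorname{Re}Y)+O(\log h)$.*
3. *If $Y\le-h^{1/3}$ and $p'=0$, then $(y',\theta')$ differs from the pure state by $e^Y(1,t_0/h)+O(\kappa e^Y)$.*
4. *The successor of a low state has type B, with $z'=y+\log(\omega-h\theta)+O(h^{-1/3})$.*

*Proof.* The integrand defining $H$ grows exponentially until the two terms of $V$ are comparable, at $t_0+O(\log h)$, and then decays exponentially. Thus
$$|H(t)-e^Y1_{t>t_0}|\le C|e^Y|\min\{1,h^Ce^{-|t-t_0|}\}.\tag{4.1}$$
For the same reason, replacing $s-h\theta$ by $\ell$ changes $H(\infty)$ by a factor $1+O(\kappa)$. Assertion 1 now follows from
$$\int_{\mathbb R}e^{ns}(\alpha+\beta e^{ns})^{-m}ds=\frac{\alpha^{1-m}}{n(m-1)\beta}.$$

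For assertion 2, let $\bar t=\max(t_0,\operatorname{Re}Y)+C\log h$. By (2.1) and (4.1), the integrand in (3.3) is $e^{y'}(1+O(e^{\bar t-t}))$ on $[\bar t,2h]$. Its integral over $t\le\bar t$ is $O(e^{y'}\log h)$.

For assertion 3, expand $F(t,1+H)$ in $H$. The derivative $\partial_XF(t,1)$ is bounded, and equals $1+O(e^{-nt})$ for $t\ge0$. By (4.1), the bump adds $e^Y(2h-t_0+O(\log h))$ to $e^{z'}$. The pure value of $e^{z'}$ is $2h+O(e^{-h})$, and the claim follows.

For assertion 4, put $A=y+\log((\omega-h\theta)/c_1)$. On $|t|\le2h^{3/5}$ we have $H(t)=e^{nt-mA}(1+O(h^{-2/5}))$. The rest of $(-\infty,2h]$ is negligible, by (2.1) and the bound $|H|\ge h^{-C}\min(e^{nt-mA},e^Y)$ for $t\ge0$. As in (3.4), the term $e^{p'}$ changes the integral by $O(|A|)$. So $e^{z'}=c_1e^A(1+O(h^{-1/3}))$. ∎

By Cauchy's estimates, the derivatives of holomorphic error terms obey the same bounds.

Let $\mathcal B$ be the box of type A states with $-0.4\le(m-1)(y/h-1)\le0.5$. Assertion 2 applies on $\mathcal B$, and there
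$$\frac{\partial(y',\theta')}{\partial(y,\theta)}=\begin{pmatrix}-(m-1)+O(\kappa)&O(1)\\O(\kappa)&O(\kappa)\end{pmatrix},\qquad\frac{\partial y'}{\partial q}=m+O(\kappa).\tag{4.2}$$
The other derivatives with respect to the edges are $O(\kappa)$.

For a small constant $c_0$, the cone $|\dot\theta|\le c_0|\dot y|$ is mapped into $|\dot\theta|\le C\kappa|\dot y|$. On this narrower cone, $\dot y$ is multiplied by $-(m-1)+O(\kappa)$. A vector whose image lies outside the first cone is contracted by $O(\kappa)$. Since $\mathcal B$ is convex, the same statements hold for differences of orbits.

Two steps after a low state the orbit is in $\mathcal B$, with
$$y''=c+m^2q-n^2\omega-(m^2-1)y-m(m-1)\log\ell-(m-1)\log(\omega-h\theta)+O(h^{-1/3}).\tag{4.3}$$
The derivatives of $\theta''$ are $O(\kappa)$.

Start from the pure state with $p=0$ and constant real $q$, and put $\hat y=y-q+(m-1/m)h$. Then
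$$\hat y''=(m^2-1)\big(q-(n-1/m)h\big)+O(\log h),$$
while $\hat y\mapsto-(m-1)\hat y+O(\log h)$ on $\mathcal B$. For large $C$, consider the sets of $q$ for which $(-1)^s\hat y$, at step $s$, leaves $[-C\log h,C\log h]$ upwards or downwards. They are open, disjoint and non-empty. Hence for some
$$d_0=(n-1/m)h+O(\log h)$$
the orbit keeps $y=h+O(\log h)$ forever. We call it the *critical orbit*. By (3.4), the kick of its one state of type B is
$$U_0=e^{-(1-1/m)h+O(\log h)}.$$
For the rest of this section we set $p=0$ and $q=d_0$.

### 4.2 Passes and visits

A *pass of duration $t$* consists of a low state, a state of type B, and $t$ states of type A, all but the last of which lie in $\mathcal B$. We consider passes whose last state emits a bump with size in the strip
$$\mathcal S=\{-1.05h\le\operatorname{Re}Y\le h^{5/6},\ |\operatorname{Im}Y|\le c\}.$$
The next state is called a *visit*. It is determined by $Y$ and by the coordinate $\theta$ of the emitting state, which we denote by $\vartheta$.

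The variable $\vartheta$ is nearly a function of $Y$. Take a small complex disc in the $y$-direction through a point of the critical orbit in $\mathcal B$, and iterate it $2\lceil\log h\rceil$ times. By (4.2) this gives a holomorphic graph $\vartheta=\vartheta_*(Y)$ over $\mathcal S$, real on the reals and of slope $O(\kappa)$. Two emitting states with the same $Y$ differ by a vector outside the cone, and so do their predecessors. Therefore every pass of duration at least $c\log h$ ends with
$$\vartheta=\vartheta_*(Y)+O(h^{-\infty}).\tag{4.4}$$

For the moment we reset $\vartheta$ to $\vartheta_*(Y)$ at every visit. A pass then becomes a map of the single variable $Y$. Let $U(Y)$ be the kick of the type B state that follows the visit $Y$. Fix an even $t_*$ with $\mu:=(m^2-1)(m-1)^{t_*}\asymp h^{1/2}$.

**Lemma 4.2.** *The passes of even duration $t\in[h^{2/5},h^{4/5}]$ and of duration $t_*$ have holomorphic inverse branches $\Psi_t$ and $\Psi_*$ on $\mathcal S$, real on the reals, with*
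$$\begin{aligned}\Psi_t(Y)&=\log(h-Y)-t\log(m-1)+O(1),&\Psi_t'(Y)&=-\frac{1+O(h^{-1/6})}{h-Y},\\ \Psi_*(Y)&=\frac{h-Y}{\mu}(1+o(1)),&\Psi_*'(Y)&=-\frac{1+O(h^{-1/6})}{\mu}.\end{aligned}\tag{4.5}$$
*Put $Y_*=\Psi_*(-\frac32h^{3/4})$ and $a=U(Y_*)$. Then $a\asymp U_0e^{-(m-1)Y_*}$, and for a constant $c_2>0$,*
$$U(Y)=\begin{cases}U_0-c_2U_0e^Y(1+O(h^{-1/6})),&-Ch^{4/5}\le Y\le-h^{1/3},\\ ae^{-(m-1)(Y-Y_*)}(1+O(h^{-1/6})),&ch^{1/2}\le Y\le Ch^{1/2}.\end{cases}\tag{4.6}$$

*Proof.* Let $Y$ lie in one of the two ranges in (4.6). The emitting state has $y=(mh-Y)/(m-1)+O(\log h)$. Hence $t_0/h=b+O(h^{-1/5})$, where $b=m^2/(m^2-1)$.

In the first range, the visit differs from the pure state by $e^Y(1,b)+O(h^{-1/5}e^Y)$. By (4.3), $y''$ differs from its value on the critical orbit by $-c_3e^Y(1+O(h^{-1/5}))$, where
$$c_2=(m-1)\Big(1-\frac b{m-1/n}\Big)>0,\qquad c_3=mc_2+m-1-b>0.$$
In the second range, the difference is $-(m^2-1)Y+O(1)$, with derivative $-(m^2-1)+O(h^{-1/3})$.

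In both cases the difference vector and its derivative in $Y$ lie in the narrow cone. Over $t$ steps their $y$-components are multiplied by $(m-1)^t(1+O(t\kappa))$, and $t\kappa=O(h^{-1/6})$. The critical orbit emits bumps of size $h+O(\log h)$. Solving for the initial visit gives (4.5).

The resulting orbits are indeed passes. Their deviations from the critical orbit alternate in sign and grow by about $m-1\ge6$ per step. So the last state has $(m-1)(y/h-1)\le2.1$, and all earlier ones lie in $\mathcal B$.

Finally, by (3.4) and Lemma 4.1, $\log U=y'+\log(q-y')+\mathrm{const}+O(1/h)$, where $y'=\mathrm{const}-(m-1)(y+\log\ell)+O(\kappa)$. Inserting the coordinates of the visit, and using the differentiated estimate in the first range, gives (4.6) and the size of $a$. ∎

### 4.3 Generating a polynomial

**Proposition 4.3.** *Fix a degree. There are real numbers $\lambda\in[h^{-C},h^{-3}]$ and $J=O(U_0)$, and an integer $L'=O(h^{4/5})$, with the following property. For each real polynomial $P$ of at most that degree, with coefficients $O(1)$, there is a real $Y_P=O(h^{4/5})$ such that, uniformly for bounded complex $x$, the orbit of the visit $Y_P+\lambda x$*

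1. *makes boundedly many passes, which take $L'$ steps in total;*
2. *ends with a bump of size $-h+o(1)$;*
3. *emits kicks with sum $J+a(P(x)+o(1))$.*

*This remains true without resetting $\vartheta$, provided the initial visit satisfies (4.4).*

*Proof.* We build the itinerary backwards by prepending branches. At each stage the first visit is $Y^0+\lambda x$. Let $aS(x)$ be the sum of the kicks, less $U_0$ for each pass that starts at a negative $Y$. We begin with no passes, $Y^0=-h$, $\lambda=h^{-3}$ and $S=0$.

Prepending $\Psi$ replaces $(Y^0,\lambda)$ by $(\Psi(Y^0),\Psi'(Y^0)\lambda)$. By (4.5) and Cauchy's estimates, the deviation $\zeta=\lambda x$ of the former first visit is then replaced by
$$\zeta+O(h^{-1/6}\zeta^2),\tag{4.7}$$
uniformly on a fixed disc.

Call a branch *idle* if the new visit lies in $[-2h^{3/4},-h^{3/4}]$. An idle branch adds only $O(h^{-\infty})$ to $S$, reverses the sign of $\lambda$, and reduces $|\lambda|$ by a factor of order $h$.

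We use two kinds of block. Each adds to $S$ a term $A\,\Omega(\lambda'x)$, where $A>0$ and $\lambda'$ is the scale of the new visit.

* A *negative block* is one branch $\Psi_t$ with $t\asymp h^{1/2}$. By (4.6), $\Omega(\zeta)=-e^{\zeta}+O(h^{-1/6})$ on a fixed disc. The choice of $t$ gives $A$ any value in $[h^{-C},h^C]$, up to a bounded factor.
* A *positive block* is obtained by prepending an idle $\Psi_t$ and then $\Psi_*$. Here $\Omega(\zeta)=e^{-(m-1)\zeta}+O(h^{-1/6})$. As $t$ varies, the new visit runs through an $O(h^{-1/2})$-dense subset of $[Y_*-ch^{1/4},Y_*+ch^{1/4}]$. So $A$ can take any value in $[h^{-C},h^C]$, up to a factor $1+O(h^{-1/6})$.

The scale $\lambda'$ is independent of $t$ up to a factor $1+O(h^{-1/6})$. By first inserting an idle branch if necessary, we make $\lambda'>0$ in negative blocks and $\lambda'<0$ in positive blocks. The coefficient of $x^j$ in the added term is then
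$$-\frac{A|\lambda'|^j}{j!}\big(1+O(h^{-1/6})\big)\qquad\text{or}\qquad\frac{A((m-1)|\lambda'|)^j}{j!}\big(1+O(h^{-1/6})\big).\tag{4.8}$$
By (4.7), these descriptions survive the prepending of boundedly many idle branches.

Say that the itinerary has *order* $j$ if
$$S=P+Q+o(1),\qquad\deg Q\le j,$$
where, for some constant $\sigma$, the real polynomial $Q$ has coefficients $O(h^\sigma)$ and $|\lambda|\le h^{-\sigma-2}$. The empty itinerary has order equal to the given degree, with $Q=-P$ and $\sigma=1$.

Suppose the order is $j$. Prepend a block for which (4.8) is $O(h^{\sigma+1})$, and then some idle branches. By (4.7), the old sum changes by $O(h^\sigma|\lambda|)+o(1)=o(1)$. The part of the new term of degree above $j$ is $O(h^{\sigma+1}|\lambda'|)=o(1)$. Its lower coefficients are bounded by a fixed power of $h$. So, with enough idle branches, the order is again $j$, with a larger $\sigma$. The coefficient $Q_j$ of $x^j$ has changed by (4.8).

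First use a negative block to make $Q_j$ negative and of order $h^{\sigma_0}$, where $\sigma_0=\sigma+1$. Next use positive blocks, each with (4.8) equal to $(1-h^{-1/12}+O(h^{-1/6}))|Q_j|$. Each of them keeps $Q_j$ negative and reduces it by a factor of order $h^{1/12}$. After $\lceil12\sigma_0\rceil+1$ such blocks we have $Q_j=o(1)$, so the order is $j-1$. Descending through $j=0$ gives $S=P+o(1)$.

The number and kinds of branches depend only on the degree. Their total duration is even and $O(h^{3/4})$. Prepend one more branch $\Psi_t$, which brings the total to $2\lfloor h^{4/5}/2\rfloor$ and adds $O(h^{-\infty})$ to $S$. An extra idle branch before it, if needed, makes $\lambda>0$. Now $J$ and $L'$ are independent of $P$. By (4.5), so is $\lambda$, up to a factor $1+o(1)$ that can be absorbed in $x$.

Finally, the estimates in the proof of Lemma 4.2 are uniform in $\vartheta$. By Cauchy's estimates, changing $\vartheta$ by $O(h^{-\infty})$ changes the next $Y$ by $O(h^{-\infty})$ and the kick by $O(h^{-\infty})a$. There are boundedly many passes, each with polynomially bounded derivative. By (4.4), the resetting can therefore be omitted. ∎

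## 5 Return maps, attractors and physical measures

### 5.1 The ring inside the delay equation

**Proposition 5.1.** *Fix a map (2.2) and $\rho>0$. For every large $h$ there are a delay $\tau$, numbers $T_*>4\tau$ and $\delta=o(1)$, and affine coordinates $(\xi,v)\in\mathbb R^M\times E_0$ for $\log\varphi$, in which*
$$S_{T_*+\delta s}(\xi,v)=(\mathcal T(\xi)-s\mathbf 1,\,0)+o(1)$$
*in $C^1$ with respect to $(\xi,v,s)$, on $|\xi|,|s|\le\rho$ and $\|v\|\le1$.*

*Proof.* Since $N$ is invertible modulo $M$, we may relabel the coordinates so that $\mathcal T(\xi)_{j+N}=\xi_{j+N}+P_j(\xi_{j+N}-\xi_j)$.

*Step 1: a long first pass.* Along the critical orbit, differentiate the size of the bump emitted by the $t$-th state in $\mathcal B$ with respect to $y''$. Let $D_t$ be $m^2-1$ times this derivative. For even $t$, we have $D_t=(m-1+O(\kappa))^t$ and $D_{t+2}\asymp D_t$.

With $\lambda$ from Proposition 4.3, choose an even $t_1$ such that $\delta:=\lambda/D_{t_1}\asymp a$. Then
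$$t_1=O(h),\qquad D_{t_1}=e^{(1-1/m)h+o(h)},\qquad U_0D_{t_1}\ge e^{c\sqrt h}.$$
Moreover $U_0^2\ll\varepsilon\ll\eta\ll\delta$, each ratio being exponentially small. Apply Proposition 4.3 to the polynomials $(\delta/a)P_j$, and call the initial visits $Y^{(j)}$.

Start gap $j$ in a pure state with $|p|+|q-d_0|\le hU_0$. Add $U_0$ to $q$ at step $2$. Add $U_0$ to $p$ at step $1$ if $j\ge1$, and at step $2$ if $j\le0$. This is the timing of the first kicks in (3.3). Let $\mathcal Y_j(p,q)$ be the size of the bump that ends a pass of duration $t_1$. Wherever $\mathcal Y_j\in\mathcal S$,
$$\partial_q\mathcal Y_j=D_{t_1}(1+o(1)),\qquad\partial_p\mathcal Y_j=-D_{t_1}(1+o(1)).\tag{5.1}$$

To prove this, note from (4.3) that the derivatives of $\hat y''$ in $q$ and $p$ are $\pm(m^2-1)+o(1)$. By (4.2), the later direct influence of the edges on $\hat y$ has relative size $O(\kappa)$ in total. The deviation from the critical orbit is $O(hU_0)$ until it begins to grow geometrically, and it ends at $O(h)$. It is therefore below $h^{-2}$ except in the last $O(\log h)$ steps. Before those steps, the matrices (4.2) along the two orbits differ by $O(h^{-2})$, and they contract slopes in the cone by $O(\kappa)$. During those steps, every factor is $-(m-1)+O(\kappa)$. Since $t_1=O(h)$, the two products agree up to $1+o(1)$, which proves (5.1).

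For real $p=O(U_0)$ and $q=d_0+p\pm CU_0$ with $C$ large, the two orbits leave $\mathcal B$ before time $t_1$, with opposite signs of $(-1)^s\hat y$. This is because $U_0D_{t_1}\gg h$. By continuity, $\mathcal Y_j(p,q)=Y^{(j)}$ has a solution $q=q_j^*(p)$. It satisfies $q_j^*(0)=d_0+O(U_0)$ and, by (5.1), $(q_j^*)'=1+o(1)$.

The intermediate value theorem now gives $d=d_0+O(U_0)$ for which the relations
$$p^*_0=0,\qquad p^*_{j+N}=q_j^*(p_j^*)-d$$
close up around the ring. This choice of $d$ fixes $\tau$.

*Step 2: one cycle of the equation.* Take a history within a factor $1+O(\eta)$ of the pure history with edges $p_j^*+\delta\xi_j$, where $\xi\in\mathbb C^M$ is bounded. We apply Proposition 3.1. The estimates below show inductively that the states remain admissible.

The first kicks are $U_0(1+O(U_0))=U_0+O(\eta)$, and the other kicks in the first pass are $O(\eta)$. The true states thus follow the orbits of Step 1 with errors $O(\eta)$ per step. After amplification these total at most $h^C\eta D_{t_1}\le e^{-ch}$. By (5.1), the first visit of gap $j$ is
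$$Y^{(j)}+\lambda(\xi_{j+N}-\xi_j+o(1)).$$
It satisfies (4.4), since exponentially small perturbations over the last $O(\log h)$ steps do not affect that estimate.

During the remaining $L'$ steps the edges stay within $O(U_0)$ of $(0,d_0)$. Perturbations are amplified by at most $h^{CL'}=e^{o(h)}$. So the states stay within $e^{-ch}$ of the orbits of Proposition 4.3. The resulting error in the kicks is $O(U_0e^{-ch})=o(\delta)$.

After $L=t_1+2+L'$ steps, $q_j$ has therefore increased by
$$U_0+J+\delta\big(P_j(\xi_{j+N}-\xi_j)+o(1)\big),$$
and by (3.7) so has $p_{j+N}$. The last bumps are $O(e^{-h})$. Put $T_*=LMT+U_0+J$. By assertion 2 of Proposition 3.1, the history after time $T_*+\delta s$ is within a factor $1+O(\varepsilon)$ of the pure history with edges
$$\mathbf p^*+\delta(\mathcal T(\xi)-s\mathbf 1+o(1)).\tag{5.2}$$

*Step 3: coordinates.* The logarithm of the pure history is holomorphic in $\mathbf p$ near $0$, with bounded derivatives and jumps $O(\varepsilon)$ at the junctions. For $|\mathbf p|=O(U_0)$ it thus equals $\psi+\sum p_j\chi_j+O(\varepsilon)$, where $\psi$ and $\chi_j$ are real and continuous and $\|\chi_j\|\le C$.

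Let $E_0$ be the space of continuous functions that vanish at the left endpoints of the $M$ pieces. At the endpoint of piece $j$, the function $\chi_j$ equals $1$ for a window and $-m$ for a plateau, while the other $\chi_l$ vanish, all up to $O(\varepsilon)$. Hence the splitting $\operatorname{span}\{\chi_j\}\oplus E_0$ has uniformly bounded projections. Define coordinates by
$$\log\varphi=\psi+\sum_j(p_j^*+\delta\xi_j)\chi_j+\eta v,\qquad v\in E_0.$$
Since $\varepsilon=o(\eta)$, formula (5.2) gives the asserted convergence uniformly for bounded complex $(\xi,v)$ and bounded real $s$. The solution map is holomorphic in $(\xi,v)$, so its derivatives in these variables converge as well.

*Step 4: the derivative in $s$.* For a real solution put $g=1+(\log x)'=Rf(x(t-\tau))/x(t)>0$. On the first delay interval, $\log f(x(t-\tau))$ is within $O(1)$ of a $C$-Lipschitz function, and $g$ is initially bounded. Variation of constants gives $g\le C$ there. Afterwards
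$$g'(t)=g(t)\big[\beta(t)(g(t-\tau)-1)+1-g(t)\big],$$
where $\beta(t)\in(-m,1)$ is the value of $xf'(x)/f(x)$ at $x(t-\tau)$. The bracket is at most $\max(n,g(t-\tau))-g(t)$. Thus $g$ and $g'$ stay bounded, uniformly in $h$.

The second $s$-derivative of the coordinates is therefore $O(\delta^2/\eta)=o(1)$. Together with uniform convergence, this gives convergence of the first $s$-derivative. ∎

### 5.2 Proofs of the main results

*Proof of Theorem 1.2.* Choose $\mathcal T$ and $K$ by Lemma 2.1. Take $\rho$ much larger than all coordinates that occur in the first $K$ iterates. By Proposition 5.1,
$$S_{KT_*+\delta s}(\xi,v)=(\mathcal T^K(\xi)-s\mathbf 1,0)+o(1)\quad\text{in }C^1.\tag{5.3}$$
Let $\Sigma=\{\xi_0=0\}\cong W\times E_0$ and $E=\mathbb R^k\times E_0$. By (5.3), there is exactly one $s\in[-\rho,\rho]$ for which the image lies in $\Sigma$, and we may assume $|s|\le\rho/4$.

The semiflow is $C^2$ jointly in time and history for $t>3\tau$. The implicit function theorem gives a $C^2$ return map, which is as close to $(G(w),0)$ as we wish. The same holds for the map to $\Sigma$ from histories with $|\xi_0|<1$, since $\mathcal T$ commutes with translation along $\mathbf 1$. ∎

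The last proof uses two classical results.

* Nussbaum [15]: for a delay equation such as (1.1), with constant delay and $f$ analytic on $(0,\infty)$, every solution on $\mathbb R$ with values in a compact subset of $(0,\infty)$ is real analytic.
* Bowen [5, Ch. 1]: a Hölder function $\Phi$ on a two-sided full shift has an ergodic Gibbs measure. It gives each cylinder of length $j$ a mass comparable to $\exp(\Phi_j-j\mathcal P)$. Here $\Phi_j$ is the Birkhoff sum at any point of the cylinder and $\mathcal P$ is the pressure.

*Proof of Theorem 1.1.* Apply Theorem 1.2 on $\mathbb C^k=\mathbb R^{2k}$, with $G(w)_l=w_l^2/|w_l|^2$ near the unit torus. Let $\alpha\in\mathbb T^k$ denote the angles, and include the radial variables in $v$. On $\mathbb T^k\times B$, for a closed ball $B$, we obtain
$$\Pi(\alpha,v)=(2\alpha+e_1(\alpha,v),\,e_2(\alpha,v)),\qquad\|e_1\|_{C^1}+\|e_2\|_{C^1}=O(\epsilon_0).\tag{5.4}$$
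Rescale the delay to $1$. The solution map and its first derivatives then depend continuously on the parameters, uniformly on bounded sets of $\log\varphi$. So (5.3) and (5.4) persist on an open set of parameters. The rest of the proof uses only these two estimates.

*The attractor.* Given a two-sided orbit $(\alpha_j)$ of the doubling map, an orbit $(\alpha_j+\beta_j,v_j)$ of $\Pi$ is a solution of
$$\beta_j=\tfrac12\big(\beta_{j+1}-e_1(\alpha_j+\beta_j,v_j)\big),\qquad v_{j+1}=e_2(\alpha_j+\beta_j,v_j).$$
For small $\epsilon_0$ the right-hand side is a contraction, both in the supremum norm and with weights $(2/3)^{|j|}$. There is thus a unique solution with $\beta=O(\epsilon_0)$, and $(\beta_0,v_0)$ depends Hölder continuously on $(\alpha_j)$. Let $\Lambda_0$ be the compact set of the resulting points at time $0$.

Conversely, the angles along any forward orbit of $\Pi$ are $O(\epsilon_0)$-shadowed by the doubling orbit of a unique point $\pi(\alpha,v)$. The same equations, on half-lines, show that points with equal $\pi$ have exponentially asymptotic orbits. They also show that all orbits approach $\Lambda_0$ uniformly.

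The map $\Pi$ is injective on $\Lambda_0$. Indeed, if $\Pi\varphi=\Pi\tilde\varphi$, analyticity shows that the complete solutions through $\varphi$ and $\tilde\varphi$ are translates of each other, by at most $\rho\delta/2$. Both points lie in $\Sigma$, and $\varphi$ is in the image of $\Pi$. Uniqueness of $s$ in (5.3) forces $\varphi=\tilde\varphi$. Therefore $\Pi|_{\Lambda_0}$ is conjugate to the product of $k$ solenoid maps.

An open neighbourhood $\mathcal U$ of $\Lambda_0$ in $C_+$ flows into $\mathbb T^k\times B$. Every point of $\Lambda=\bigcup_{t\ge0}S_t\Lambda_0$ reaches $\Lambda_0$ in bounded time. Hence $\Lambda$ is compact and asymptotically stable, which proves assertion 1.

*Hyperbolicity.* By (5.4), the cone $\|\dot v\|\le|\dot\alpha|$ is strictly invariant, and its vectors are expanded by $2-O(\epsilon_0)$. A vector whose image lies outside it is contracted by $O(\epsilon_0)$. The cone criterion gives a Hölder continuous $k$-dimensional unstable bundle over $\Lambda_0$ and a complementary stable bundle. This proves assertion 2.

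*The measure.* Let $\mathcal J_j$ be the unstable Jacobian of $\Pi^j$ on $\Lambda_0$. Let $\Gamma$ be a compact $C^2$ graph of slope at most $1$ over a ball in $\mathbb T^k$, or over $\mathbb T^k$ itself. For a dyadic cube $I$ of side $2^{-j}$ and a point $\varphi\in\Lambda_0\cap\pi^{-1}I$, we have
$$\operatorname{vol}(\Gamma\cap\pi^{-1}I)\le C/\mathcal J_j(\varphi).\tag{5.5}$$
Indeed, in the universal cover $\Pi^j$ maps this set injectively to a graph over a set within $O(\epsilon_0)$ of a unit cube. The distortion is bounded, because at time $i$ the points and tangent planes are within $C(c^i+c^{j-i})$ of $\Pi^i\varphi$ and its unstable space, for some $c<1$.

For $\Gamma=\mathbb T^k\times\{0\}$ the image also covers a cube of side $1/2$. So the reverse of (5.5) holds as well, with another constant. Summing over $I$ shows that $-\log\mathcal J_1$ has pressure zero.

Code the solenoids by binary digits, and let $\nu_0$ be the image on $\Lambda_0$ of the Gibbs measure of $-\log\mathcal J_1$. It is ergodic and has full support. By (5.5), $\pi_*\operatorname{vol}_\Gamma\le C\pi_*\nu_0$. Whether a point is $\nu_0$-generic depends only on its image under $\pi$. Birkhoff's theorem thus shows that almost every point of every such $\Gamma$ is generic.

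Let $\nu$ be the normalised suspension of $\nu_0$ under the return time. It is ergodic with support $\Lambda$, and by assertion 2 it has exactly $k$ positive exponents. The time averages of $\nu_0$-generic points converge to $\nu$.

Finally, take a Gaussian measure of full support for $\log\varphi$. Its Cameron–Martin space is dense. Near any point of $\mathcal U$, choose a $k$-dimensional subspace of it that is close to the angular directions. The semiflow carries small discs parallel to this subspace into graphs $\Gamma$ as above. The conditional measures on these discs are absolutely continuous. Fubini's theorem and a countable cover of $\mathcal U$ prove assertion 3. ∎
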